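# Roth's exponent for the approximation of elements of a multiplicative group

Claude

*Autonomous unpublished manuscript*

*A complete list of the exceptions*

**Abstract.** In 2004 Corvaja and Zannier proved that $\|\delta qu\|\ge H(u)^{-\epsilon}q^{-d-\epsilon}$ for $u$ of degree $d$ in a finitely generated group, apart from pseudo-Pisot and trivial cases and finitely many exceptions. We lower the exponent $d$ to the optimal value $1$ and determine all the infinite families of exceptions which then appear (Thm. 1). The approximating fraction is the trace of $\delta u$, or the reciprocal of the trace of $1/(\delta u)$, or, in degree two, a quotient of consecutive terms of a Lucas sequence. The same list holds over any number field and for any finite set of places. The heights of the remaining solutions lie in a number of intervals bounded in terms of the rank, the degree, the number of places and $\epsilon$.

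## §1 Introduction

In 1957 Mahler [M] showed that the powers of a non-integral rational number $>1$ do not come exponentially close to the integers, and he asked what happens for algebraic numbers. Corvaja and Zannier [CZ] settled this question, and one of Mendès France, by means of a Thue–Roth inequality with a moving target.

Write $H$ for the absolute Weil height and $\|\cdot\|$ for the distance to $\mathbf Z$. An algebraic number is *pseudo-Pisot* if it has modulus $>1$, its other conjugates have modulus $<1$, and its trace is an integer. Let $\Gamma\subset\overline{\mathbf Q}^\times$ be a finitely generated group, $\delta\in\overline{\mathbf Q}^\times$ and $\epsilon>0$. The Main Theorem of [CZ] says that
$$0<\|\delta qu\|<H(u)^{-\epsilon}q^{-d-\epsilon},\qquad d=[\mathbf Q(u):\mathbf Q],\tag{1.1}$$
has only finitely many solutions $q\ge1$, $u\in\Gamma$ such that $|\delta qu|>1$ and $\delta qu$ is not pseudo-Pisot.

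This has been extended to linear combinations by Kulkarni, Mavraki and Nguyen [KMN], Nair, Kumar and Rout [NKR], and Kumar and Prasad [KP]. There are simultaneous and inhomogeneous versions in [KT], [K] and [Bh]. In the last paper Bhat also relaxes the side conditions in (1.1), using the symmetry $\delta u\mapsto1/(\delta u)$. To our knowledge, none of these works lowers the exponent $d$ in (1.1). Roth's exponent $1$ follows from Vojta's theorem [V], but only in the range $\log H(u)=o(\log q)$.

We obtain Roth's exponent in the whole range.

**Theorem 1.** *Let $\Gamma,\delta,\epsilon$ be as above. Consider the solutions of*
$$|\delta qu-p|<H(u)^{-\epsilon}q^{-1-\epsilon}\tag{1.2}$$
*in $u\in\Gamma$ and integers $p\ne0$, $q\ge1$. Put $\theta=\delta u$ and $\operatorname{Tr}=\operatorname{Tr}_{\mathbf Q(\theta)/\mathbf Q}$. All but finitely many solutions satisfy one of the following:*

*(a) $p/q=\operatorname{Tr}\theta$;*

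*(b) $q/p=\operatorname{Tr}(1/\theta)$;*

*(c) $\theta$ is quadratic, with conjugate $\theta'$, and $p/q=(\theta^{j+1}-\theta'^{\,j+1})/(\theta^j-\theta'^{\,j})$ for some $j\in\mathbf Z$.*

The exponent cannot be lowered, and each of the three cases occurs infinitely often; see the Appendix. In terms of continued fractions, a real $\theta\in\Gamma$ of degree $\ge3$ and large height has $a_{i+1}\le(q_iH(\theta))^\epsilon$ at all its nonzero convergents $p_i/q_i$, with at most two exceptions.

Theorem 1 also gives the best exponent when, as in [CZ], only pseudo-Pisot numbers are excluded. Since $\delta$ can be absorbed into $\Gamma$, we use the degree of $\delta u$.

**Corollary.** *There are only finitely many pairs $q\ge 1$, $u\in\Gamma$ such that $\delta u$ has degree $n\ge3$, $|\delta qu|>1$, $\delta qu$ is not pseudo-Pisot, and*
$$\|\delta qu\|<H(u)^{-\epsilon}q^{-\frac n{n-1}-\epsilon}.$$
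*Among the pairs with $|\delta u|\ge1$, the same holds with $1$ in place of $n/(n-1)$.*

The value $n/(n-1)$ is optimal for every $n$. In degrees $1$ and $2$ the exponent of [CZ] is already sharp.

Our second theorem allows groups of finite rank, where the degree is unbounded.

**Theorem 2.** *Let $\Gamma\subset\overline{\mathbf Q}^\times$ have finite rank, and let $\psi$ be a positive function on the positive integers with $\psi(d)/\log d\to\infty$. All but finitely many solutions $\theta\in\Gamma$, $p\neq0$, $q\ge1$ of*
$$|q\theta-p|<q^{-1}\,(2qH(\theta))^{-\psi(d)},\qquad d=[\mathbf Q(\theta):\mathbf Q],\tag{1.3}$$
*satisfy (a), (b) or (c).*

We do not know whether the exponent of $q$ in (1.3) can be kept at $1+\epsilon$ as $d\to\infty$.

Both theorems come from a uniform result over number fields. Let $k$ be a number field. Its absolute values are normalized as in §2, and each is extended in some way to $\overline{\mathbf Q}$. For a finite set $S$ of places of $k$ and $x\in k^\times$, put
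$$N_S(x)=\prod_{w\notin S}\max\{|x|_w,|x|_w^{-1}\}.$$
For $k=\mathbf Q$, $S=\{\infty\}$ and a reduced fraction $x=p/q$, this is $|pq|$.

**Definition.** An element $x\in k^\times$ is *special for* $\theta\in\overline{\mathbf Q}^\times$ if (a), (b) or (c) holds with $x$ in place of $p/q$, where traces, degrees and conjugates are taken over $k$.

**Main Theorem.** *Let $S$ be a set of $s\ge1$ places of $k$, let $\Gamma\subset\overline{\mathbf Q}^\times$ be a group of finite rank $r$, and let $d\ge1$ and $0<\epsilon\le1$. There are only finitely many pairs $(\theta,x)\in\Gamma\times k^\times$ such that $[k(\theta):\mathbf Q]\le d$, $x$ is not special for $\theta$, and*
$$\prod_{w\in S}\min\{1,|1-\theta/x|_w\}<N_S(x)^{-1}\,\bigl(H(x)H(\theta)\bigr)^{-\epsilon}.\tag{1.4}$$
*More precisely, the corresponding numbers $3H(x)H(\theta)$ lie in at most*
$$\exp\bigl(c(d)\,(r+s)\,\epsilon^{-6d}\bigr)$$
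*intervals $[B,B^2]$, where $c(d)$ is effectively computable and depends only on $d$.*

For fixed $\theta$, the finiteness assertion is the Roth–Ridout theorem with targets $0,\infty,\theta$. As in that theorem, we cannot locate the intervals effectively. The number of pairs themselves cannot be bounded in terms of $d,r,s,\epsilon$.

The proof has two parts. The first applies the Subspace Theorem to $x$ and $1$, multiplied by a large set of monomials in the conjugates of $\theta$. It shows that $x$ is a rational function of these conjugates, and that this function satisfies a formal analogue of (1.4). The device of multiplying by many monomials is borrowed. It goes back to Steinmetz in Nevanlinna theory, and it appears in Ru–Vojta [RV], Corvaja–Zannier [CZ2] and Levin [L]. We treat weights on a subspace as in [FW] and [EF], and we split the solutions into classes as in [ESS].

The second part, Lemma 1 below, determines all such rational functions. It is the main new ingredient.

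## §2 Proofs

For a place $v$ of a number field $K$, lying above the place $p$ of $\mathbf Q$, we normalize $|\cdot|_v$ so that it restricts to $|\cdot|_p^{[K_v:\mathbf Q_p]/[K:\mathbf Q]}$. Then the product formula holds and $H(a)=\prod_v\max\{1,|a|_v\}$. We put $h=\log H$. In this section $c$ denotes effective positive constants depending only on $d$, not always the same.

Let $K/k$ be a finite Galois extension with group $G$, and let $X$ be a lattice on which $G$ acts. We write $K[X]$ for the ring of Laurent polynomials $\sum_{m\in X}a_mt^m$. The group $G$ acts on both coefficients and exponents. A *term* is an element $at^m$ with $a\ne0$.

For a real linear form $\ell$ on $X$, the *degree* of $f\in K[X]$ with respect to $\ell$ is the maximum of $\ell$ on the support of $f$; it is $-\infty$ for $f=0$. The degree is additive on products, so it extends to quotients.

**Lemma 1.** *Let $y_1,\dots,y_n$ be the distinct conjugates of a term under $G$. Let $\ell_1,\dots,\ell_n$ be linear forms on $X$ such that $\ell_j(gm)=\ell_i(m)$ whenever $gy_i=y_j$, and let $\deg_i$ be the degree with respect to $\ell_i$. Let $P,Q\in K[X]$ be nonzero, with supports $\mathcal P,\mathcal Q$. Suppose that $P/Q$ is fixed by $G$ and that*
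$$\sum_{i=1}^n\bigl(\deg_iQ+\deg_i(y_iQ-P)\bigr)<\sum_{i=1}^n\ell_i(m+m')\quad\text{for all }m\in\mathcal Q,\ m'\in\mathcal P.\tag{2.1}$$
*Then $P/Q=\sum y_i$, or $Q/P=\sum y_i^{-1}$, or $n=2$ and $P/Q=(y_1^{j+1}-y_2^{j+1})/(y_1^j-y_2^j)$ for some $j\in\mathbf Z$.*

*Proof.* If $P/Q$ is one of the $y_i$, then $n=1$ and we are done. Otherwise let $e_i$ be the exponent of $y_i$. The real number
$$\omega=\ell_i(e_i)-\deg_i(y_i-P/Q)$$
does not depend on $i$. For $m\in X$ put
$$D_i(m)=\deg_iQ-\ell_i(m),\qquad D_i'(m)=D_i(m-e_i),\qquad\tau_{ij}=\ell_i(e_i-e_j).$$
Then $D_i'(m+e_j)=D_i(m)+\tau_{ij}$. The matrix $(\tau_{ij})$ is invariant under $G$, which permutes the indices transitively.

By the definition of $\omega$,
$$D'_i(m)<\omega\ \Longrightarrow\ t^m\text{ has the same coefficient in }P\text{ and in }y_iQ.\tag{2.2}$$
Hypothesis (2.1) becomes
$$\sum_iD_i(m)+\sum_iD'_i(m')<n\omega\qquad(m\in\mathcal Q,\ m'\in\mathcal P).\tag{2.3}$$

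We have $D_i\ge0$ on $\mathcal Q$. So for each $m'\in\mathcal P$ there is an $i$ with $D_i'(m')<\omega$. For any such $i$, (2.2) gives $m'-e_i\in\mathcal Q$, whence $D'_i(m')\ge0$. It follows that $\omega>0$, that every $D_i'$ is nonnegative on $\mathcal P$, and that each term of $P$ is a term of some $y_iQ$.

Put $I(m)=\{i:D_i(m)\ge\omega\}$ and $J(m')=\{i:D'_i(m')\ge\omega\}$. By (2.3),
$$\#I(m)+\#J(m')\le n-1\qquad(m\in\mathcal Q,\ m'\in\mathcal P).\tag{2.4}$$
For $n=1$, this and (2.2) give $P=y_1Q$. So we may assume $n\ge2$.

*Step 1: leading terms.* Call a linear form $\varphi$ *generic* if it is injective on $X$. Generic forms are dense. Let $m\in\mathcal Q$ and $m'\in\mathcal P$ maximize a generic $\varphi$, and let $z$ be the term of $P$ at $m'$ divided by the term of $Q$ at $m$. For an index $i$ with $y_i\ne z$, (2.2) gives the following.

- If $\varphi(m+e_i)>\varphi(m')$, then $i\in I(m)$.
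- If $\varphi(m+e_i)<\varphi(m')$, then $i\in J(m')$.
- If $m+e_i=m'$, then $i$ lies in both sets.

By (2.4) there must be an index $a$ with $y_a=z$, the third case cannot occur, and
$$I(m)=\{i:\varphi(e_i)>\varphi(e_a)\},\qquad J(m')=\{i:\varphi(e_i)<\varphi(e_a)\}.$$
In particular $e_i\neq e_a$ for $i\ne a$. By transitivity, all the $e_i$ are distinct.

Equality holds in (2.4) for this pair $m,m'$. Applying (2.4) to the $m$ of one generic form and the $m'$ of another, we see that $\kappa=\#I(m)$ does not depend on $\varphi$. So $a$ is always the index for which exactly $\kappa$ of the values $\varphi(e_i)$ exceed $\varphi(e_a)$. Since $D'_i(m')=D_i(m)+\tau_{ia}$, we also get
$$\tau_{ia}<0\ \text{ if }\varphi(e_i)>\varphi(e_a),\qquad\tau_{ia}>0\ \text{ if }\varphi(e_i)<\varphi(e_a).\tag{2.5}$$

*Step 2: reduction to $\kappa=0$.* Choose a $G$-invariant scalar product on $X\otimes\mathbf R$. The $e_i$ lie on a sphere centred at $0$, so no three are collinear. The form $\chi_0=\langle e_1,\cdot\rangle$ satisfies $\chi_0(e_1-e_i)>0$ for $i\ge2$. We can therefore choose a form $\chi_1$ such that the numbers
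$$\rho_i=\chi_1(e_i-e_1)/\chi_0(e_1-e_i),\qquad i\ge2,$$
are distinct. For $\varphi=\pm\chi_1+\lambda\chi_0$, the sign of $\varphi(e_i-e_1)$ is that of $\pm\rho_i-\lambda$.

For each sign, choose $\lambda$ so that exactly $\kappa$ of these numbers are positive and the others negative. Then perturb $\varphi$ to make it generic. In both cases $a=1$. By (2.5), the set $\{i:\tau_{i1}<0\}$ indexes both the $\kappa$ largest and the $\kappa$ smallest of the $n-1$ numbers $\rho_i$. Hence $\kappa=0$ or $\kappa=n-1$.

Since $\omega>0$, we have $\deg_iP=\deg_iQ+\ell_i(e_i)$. So the substitution $(y_i,P,Q)\mapsto(y_i^{-1},Q,P)$ preserves (2.1). It also preserves the conclusion, and it replaces $\kappa$ by $n-1-\kappa$. We may thus assume $\kappa=0$.

*Step 3: either $P/Q=\sum y_i$, or $n=2$.* By (2.5) and transitivity, $\tau_{ij}>0$ for all $i\ne j$. Some $m'\in\mathcal P$ has $\#J(m')=n-1$, so (2.3) gives
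$$\sum_iD_i(m)<\omega\qquad\text{for all }m\in\mathcal Q.\tag{2.6}$$
By (2.2), every term of every $y_jQ$ is now a term of $P$. Using (2.2) and (2.6) again, we obtain for $m\in\mathcal Q$
$$m+e_j-e_i\in\mathcal Q\iff D_i(m)+\tau_{ij}<\omega.\tag{2.7}$$
If $\tau_{ij}\ge\omega$ for all $i\ne j$, the sets $\mathcal Q+e_i$ are disjoint. Then $P=(\sum y_i)Q$ and we are done.

Otherwise there is $j\ne1$ with $\tau_{1j}<\omega$. Take $m_0\in\mathcal Q$ with $D_1(m_0)=0$. By (2.7), $m_0+e_j-e_1\in\mathcal Q$. Evaluating $D_j$ at this point gives $D_j(m_0)\ge\tau_{j1}$. On the other hand $m_0+e_1-e_j\notin\mathcal Q$, because $D_1$ is negative there. So (2.7) gives $D_j(m_0)+\tau_{j1}\ge\omega$. Together these imply $D_j(m_0)\ge\omega/2$.

By (2.6), the index $j$ is therefore unique, and $\tau_{j1}<\omega$. By transitivity, the indices split into pairs $\{i,j\}$ with $\tau_{ij}=\tau_{ji}=\tau$, where $\tau<\omega$ is the same for all pairs.

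For such a pair, $D_i+D_j$ is invariant under translation by $e_j-e_i$. Translate $m_0$ repeatedly by this vector for as long as it stays in $\mathcal Q$. At the last point $D_i\ge\omega-\tau$, by (2.7). Hence
$$D_i(m_0)+D_j(m_0)\ge\omega-\tau.$$
The pair containing $1$ contributes at least $\tau$ to $\sum_iD_i(m_0)$. By (2.6) there is no other pair, so $n=2$.

*Step 4: the case $n=2$.* Put $f=e_2-e_1$. Split $\mathcal Q$ into maximal progressions $m,m+f,\dots,m+(j-1)f$. The terms of $y_1Q$ and $y_2Q$ are all terms of $P$, so consecutive terms of $Q$ along a progression have ratio $y_2/y_1$. Thus, for some term $b$, a progression contributes
$$b\,\frac{y_1^j-y_2^j}{y_1-y_2}\ \text{ to }Q,\qquad b\,\frac{y_1^{j+1}-y_2^{j+1}}{y_1-y_2}\ \text{ to }P.$$
The contributions to $P$ have disjoint supports and exhaust $P$. It remains to show that all progressions have the same length $j$.

Put $D=D_1(m)+D_2(m)$. We have three inequalities.

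- From (2.3) with $m'=m+e_1$, we get $2D+\tau<2\omega$.
- From $D_2(m+(j-1)f)\ge0$, we get $D\ge(j-1)\tau$.
- By maximality and (2.7), $D_2(m)+\tau\ge\omega$ and $D_1(m)+j\tau\ge\omega$. So $D\ge2\omega-(j+1)\tau$.

Substituting the last two into the first gives $(2j-1)\tau<2\omega<(2j+1)\tau$. This determines $j$. ∎

Our Diophantine tool is the following result of Evertse and Ferretti [EF, Theorem 2.1].

*Let $\nu\ge2$ and $0<\eta\le1$. For each place $v$ of $K$, let $L_{v1},\dots,L_{v\nu}$ be independent linear forms on $K^\nu$, with at most $R$ distinct forms in all. Let $c_{vi}$ be reals, almost all zero, with $\sum_ic_{vi}=0$ and $\sum_v\max_ic_{vi}\le1$. Put $\Delta=\prod_v|\det(L_{v1},\dots,L_{v\nu})|_v$ and $\mathcal H=\prod_v\max|\det|_v$, where the maximum is over all $\nu$-tuples of the forms. Then the points $\mathbf x\in K^\nu$ such that*
$$\prod_v\max_i\bigl(|L_{vi}(\mathbf x)|_vY^{-c_{vi}}\bigr)\le\Delta^{1/\nu}Y^{-\eta}\quad\text{for some }Y\ge\max\{\mathcal H^{1/R},\nu^{1/\eta}\}\tag{2.8}$$
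*lie in at most $10^6\,4^\nu\nu^{10}\eta^{-3}\log(3R/\eta)\log(\eta^{-1}\log3R)$ proper subspaces.*

For $\nu=1$, (2.8) has no nonzero solution, by the product formula.

A finite set $\Sigma$ with a function $T:\Sigma\to[1,\infty)$ will be called *spread* if the values of $T$ at any two distinct points differ by a factor at least $2$.

**Lemma 2.** *There is an absolute constant $c_0$ with the following property. Let $R\ge2$ be an integer, and let $\Sigma$ be spread with $\#\Sigma\ge e^{c_0R^2}$. Let $\mathcal F$ be a family of at most $R$ functions $f:\Sigma\to K$, containing the constant $1$, with $h(f(z))\le RT(z)$ for all $z$. Then there is $\Sigma'\subset\Sigma$ with $\#\Sigma'\ge e^{-c_0R^2}\#\Sigma$ for which the following holds.*

*Let $V$ be the $K$-span of the restrictions of $\mathcal F$ to $\Sigma'$. For each $v$, let $f_{v1},\dots,f_{v\nu}\in\mathcal F$ restrict to a basis of $V$. Let $b_{vi}$ be reals, almost all zero, with $\sum_v\max_i|b_{vi}|\le R$. If $\gamma\in\mathbf R$ satisfies*
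$$\sum_v\max_i\bigl(\log|f_{vi}(z)|_v-b_{vi}T(z)\bigr)\le\gamma T(z)\qquad\text{for all }z\in\Sigma',$$
*then $\sum_{v,i}b_{vi}\ge-\nu(\gamma+2/R)$.*

*Proof.* Take $\eta=1/(2R^2)$. For $\nu\le R$, the number of subspaces in the theorem above is at most some $Z=e^{O(R)}$.

Suppose that a nonzero function in the span of $\mathcal F$ vanishes on a proportion at least $1/(4Z)$ of the set. Then we replace the set by the zero set of this function, which lowers the dimension of the span. After at most $R$ such steps we reach a set $\Sigma'$ on which there is no such function. If $c_0$ is large, $\Sigma'$ has the required size, and also $\#\Sigma'\ge100R$.

Order $\Sigma'$ by $T$. Let $\Sigma_1$ and $\Sigma_2$ consist of its first and its last $\lceil\#\Sigma'/4\rceil$ elements. Restriction to $\Sigma_1$ is injective on $V$. So there are $z_1,\dots,z_\nu\in\Sigma_1$ and a basis $\phi_1,\dots,\phi_\nu$ of $V$ such that $f=\sum_jf(z_j)\phi_j$ for all $f\in V$. Put
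$$L_{vi}=\sum_jf_{vi}(z_j)X_j,\qquad\mathbf x(z)=(\phi_1(z),\dots,\phi_\nu(z)).$$
Then $L_{vi}(\mathbf x(z))=f_{vi}(z)$, and $\mathbf x(z)\ne0$ because $1\in V$.

Let $T_1$ be the maximum of $T$ on $\Sigma_1$. Up to sign, at most $2^R$ determinants can be formed from the $L_{vi}$, and each has logarithmic height at most $2R^3T_1$. For $z\in\Sigma_2$ we have $T(z)\ge2^{25R}T_1$. Therefore
$$\max\{\log\mathcal H,|\log\Delta|\}\le2^{R+1}R^3T_1\le T(z)/R.$$

Let $\bar b_v$ be the mean of $b_{v1},\dots,b_{v\nu}$. Put $c_{vi}=(b_{vi}-\bar b_v)/(2R)$ and $Y=e^{2RT(z)}$. If the conclusion fails, the logarithm of the product in (2.8) at $\mathbf x(z)$ is at most
$$\Bigl(\gamma+\sum_v\bar b_v\Bigr)T(z)<-2T(z)/R\le\nu^{-1}\log\Delta-\eta\log Y.$$
So (2.8) holds for every $z\in\Sigma_2$. One proper subspace then contains $\mathbf x(z)$ for at least $\#\Sigma'/(4Z)$ points $z$. This contradicts the choice of $\Sigma'$. ∎

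The next lemma allows us to fix the field generated by $\theta$.

**Lemma 3.** *Let $\Gamma\subset\overline{\mathbf Q}^\times$ have rank $r$. There are at most $e^{c(r+1)}$ fields $\mathbf Q(\theta)$ with $\theta\in\Gamma$ of degree at most $d$.*

*Proof.* Let $\Gamma_1$ be the group generated by these elements $\theta$ and their conjugates. Among the $\theta$, choose a maximal multiplicatively independent set; it has at most $r$ elements. Let $E=E(d)$ be a common multiple of the orders of the roots of unity of degree $\le d^2$. Let $F$ be generated by the $E$-th roots of unity and the conjugates of the chosen elements. Then $[F:\mathbf Q]\le E\,(d!)^r$, the group $\Gamma_1$ has rank at most $rd$, and each element of $\Gamma_1$ has a power in $F$.

If $\sigma$ fixes $F$ and $\theta$ is one of the generators of $\Gamma_1$, then $\sigma(\theta)/\theta$ is a root of unity of degree at most $d^2$. Hence $\Gamma_1^E\subset F$. Kummer theory gives $[F(\Gamma_1):F]\le[\Gamma_1:\Gamma_1^E]\le E^{rd+1}$.

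Thus all our fields lie in one Galois extension of $\mathbf Q$ of degree at most $e^{c(r+1)}$. Its group is generated by at most $c(r+1)$ elements, so it has at most $(d!)^{c(r+1)}$ subgroups of index $\le d$. ∎

We now prepare the key lemma. Put $T=\log(3H(x)H(\theta))$. Fix an extension $L/k$ of degree $n$ with $[L:\mathbf Q]\le d$. A *solution* will mean a pair $(\theta,x)\in\Gamma\times k^\times$ such that $k(\theta)=L$, $x$ is not special for $\theta$, and
$$\prod_{w\in S}\min\{1,|1-\theta/x|_w\}<N_S(x)^{-1}e^{-\epsilon T}.\tag{2.9}$$
In particular $x\ne\theta$.

Let $K$ be the Galois closure of $L/k$, with group $G$, and let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_n$ be the $k$-embeddings of $L$. For $a\in L^\times$ and $m\in\mathbf Z^n$, write $a^m=\prod\sigma_i(a)^{m_i}$. The group $G$ permutes the coordinates of $\mathbf Z^n$ in such a way that $g(a^m)=a^{gm}$.

Fix an integer $M$ with $d<M\le c/\epsilon$ and
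$$\Bigl(\frac{M+1+d}{M-d}\Bigr)^d\le1+\frac\epsilon8.$$
Call a sublattice $\Lambda\subset\mathbf Z^n$ *admissible* for a set $\Sigma$ of solutions if it is primitive and $G$-stable, has covolume at most $(4M+2)^{\operatorname{rank}\Lambda}$, and $\theta^m$ is constant on $\Sigma$ for every $m\in\Lambda$. The zero lattice is always admissible.

**Lemma 4.** *There is $C\le\exp(c(r+s)\epsilon^{-6d})$ with the following property. Let $\Sigma$ be a spread set of at least $C$ solutions, with an admissible lattice $\Lambda$. Then some subset of at least $\#\Sigma/C$ elements has an admissible lattice of larger rank.*

*Proof.* Identify $X=\mathbf Z^n/\Lambda$ with the orthogonal projection of $\mathbf Z^n$ onto $\Lambda^\perp$. This lattice has covolume $1/\operatorname{covol}\Lambda$, and every point of $\Lambda^\perp$ is within distance $d$ of it. Let $A,A',A''$ be the sets of points of $X$ of length at most $M$, $M+1$, $2M+1$ respectively. They are $G$-stable.

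Comparing unions of Voronoi cells with balls gives $\#A'\le(1+\epsilon/8)\#A$ and $\#A''\le cM^n$. So we can fix an integer $R\le c\epsilon^{-d}$ with
$$R\ge(n+2)\#A'',\qquad R\ge72/\epsilon,\qquad R\ge4n(M+1)+2d+2.$$

Let $\theta_0$ come from the element of $\Sigma$ with least $T$, and put $u=\theta/\theta_0$. Then $h(u)\le2T$. The number $u^m$ is well defined for $m\in X$, and hence so is $f(u)$ for $f\in K[X]$.

Let $e_i\in X$ be the image of the $i$-th basis vector; it has length at most $1$. The terms $y_i=\sigma_i(\theta_0)t^{e_i}$ are the distinct conjugates of $y_1$, and $y_i(u)=\sigma_i(\theta)$.

*Step 1: fixing the weights.* At the cost of a factor $2^s$, we may assume that $S_1=\{w\in S:|1-\theta/x|_w<1\}$ is the same for all the solutions considered.

Let $n_w$ be the number of places of $K$ above $w\in S$. For $v\mid w$, say that $g\in G$ *leads to* $v$ if $|ga|_v=|a|_w^{1/n_w}$ for all $a\in K$. Each $g$ leads to one place above $w$, and exactly $\#G/n_w$ elements lead to each such place. For $v$ above $S_1$, choose $g$ leading to $v$ and put $z_v=gy_1$. For all other places $v$ of $K$, put $z_v=0$.

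To a solution we attach the quantities
$$\ell_v(m)=\frac{\log|u^m|_v}T,\qquad\gamma=\frac1T\sum_{v\nmid S}\log^+|x|_v,\qquad\alpha_v=\frac{\log|x-z_v(u)|_v}T\quad(v\mid S),$$
and we put $\alpha_v=0$ for $v\nmid S$. Then $\sum_v\ell_v=0$ and $0\le\gamma\le1$. For $v\mid w$, the number $n_w\alpha_vT$ is $\log|x-\theta|_w$ if $w\in S_1$, and is $\log|x|_w$ if $w\in S\setminus S_1$. Hence $\sum_v|\alpha_v|\le2d+2$.

The product formula gives $\log N_S(x)=2\gamma T+\sum_{w\in S}\log|x|_w$. So (2.9) says that
$$\epsilon':=-\sum_v\alpha_v-2\gamma>\epsilon.\tag{2.10}$$

The vectors $\bigl((T^{-1}\log|u|_v)_v,(\alpha_v)_v,\gamma\bigr)$ have $\ell^1$-norm at most $c$, and they lie in a real vector space of dimension at most $r+s+1$. We split them into at most $(cRM)^{r+s+1}$ classes of diameter at most $1/(n(M+1)R)$. We keep the class containing the most solutions. *From now on $\ell_v,\alpha_v,\gamma,\epsilon'$ denote the values at one fixed solution of this class.*

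*Step 2: linear relations.* Let $\xi$ be an indeterminate, and let $W$ be the $K$-space of expressions $a\xi+b$ with $a,b\in K[X]$ supported in $A$ and $A'$ respectively. Such an expression defines the function $a(u)x+b(u)$ on the solutions. Write $\deg_v$ for the degree with respect to $\ell_v$. For any $a,b\in K[X]$ put
$$\mu_v(a\xi+b)=\max\{\deg_va+\alpha_v,\ \deg_v(az_v+b)\}.$$
The space $W$ has the basis
$$\mathcal B_v=\{t^m(\xi-z_v):m\in A\}\cup\{t^m:m\in A'\}.$$
For $F\in W$, the number $\mu_v(F)$ is the largest value of $\mu_v$ on the elements of $\mathcal B_v$ occurring in $F$. Moreover
$$\sum_v\sum_{F\in\mathcal B_v}\mu_v(F)=\#A\sum_v\alpha_v.$$

The vector $(\log|\sigma_iu|_v)_i$ is orthogonal to $\Lambda$, and $G$ permutes the places of $K$. Therefore
$$\sum_v\max_{m\in A'}\bigl|\log|u^m|_v\bigr|\le n(M+1)\sum_v\bigl|\log|u|_v\bigr|.$$
The same estimate applies to the difference of the normalized logarithmic vectors of two solutions.

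It follows that $\mathcal F=\bigcup_v\mathcal B_v$ consists of at most $R$ functions, whose values have logarithmic height at most $RT$, and that $\sum_v\max_{F\in\mathcal B_v}|\mu_v(F)|\le R$. It also follows that, throughout our class,
$$\sum_v\max_{F\in\mathcal B_v}\bigl(\log|F(\theta,x)|_v-\mu_v(F)T\bigr)\le(\gamma+1/R)T.$$
Indeed, the left side equals $\gamma T$ at the fixed solution, and the bound on the diameter accounts for the term $1/R$.

Apply Lemma 2 to obtain $\Sigma'$. Let $U\subset W$ be the subspace of elements vanishing on $\Sigma'$, and let $\rho=\dim U$. Then $V=W/U$ has dimension $\nu=\#A+\#A'-\rho\le3\#A$.

For each $v$, order $\mathcal B_v$ by increasing $\mu_v$. Choose a basis $F_{v1},\dots,F_{v\rho}$ of $U$ whose last nonzero coordinates are in distinct positions. The elements of $\mathcal B_v$ in the other positions give a basis of $V$. Lemma 2, applied to these bases with the weights $\mu_v$, yields
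$$\#A\sum_v\alpha_v-\sum_{v,i}\mu_v(F_{vi})\ge-\nu(\gamma+3/R).$$
By (2.10) and the choice of $M$ and $R$,
$$\sum_{v,i}\mu_v(F_{vi})+\rho\gamma\le-\epsilon'\#A+(\#A'-\#A)+\frac{9\,\#A}R<-\frac{\epsilon'}2\#A.\tag{2.11}$$
In particular $\rho>0$.

**Claim.** *There is a nonzero $f\in K[X]$, supported in $A''$, such that $f(u)=0$ on $\Sigma'$.*

Suppose not. Then every nonzero $a\xi+b\in U$ has $a\ne0$ and $b\ne0$. In particular $\rho\le\#A$. For two elements $a\xi+b$ and $\tilde a\xi+\tilde b$ of $U$, the polynomial $a\tilde b-\tilde ab$ vanishes on $\Sigma'$, so it is zero. As $K[X]$ is factorial, we get
$$U=U_0\cdot F_0,\qquad F_0=Q\xi-P,$$
where $P,Q$ are nonzero and coprime and $U_0\subset K[X]$ is a $K$-space of dimension $\rho$. Since $x\in k$, the space $U$ is $G$-stable. So $P/Q$ is fixed by $G$.

Write $F_{vi}=f_{vi}F_0$. Then $\mu_v(F_{vi})=\deg_vf_{vi}+\mu_v(F_0)$. Choose exponents $m_1,\dots,m_\rho$ such that taking the coefficients at these exponents is an isomorphism $U_0\to K^\rho$. For each $v$, the corresponding determinant of the $f_{vi}$ is nonzero, so one product in its expansion is nonzero. Hence $\sum_i\deg_vf_{vi}\ge\sum_i\ell_v(m_i)$. Summing over $v$ gives $\sum_{v,i}\deg_vf_{vi}\ge0$.

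Now (2.11) and $\rho\le\#A$ give $\sum_v\mu_v(F_0)+\gamma<-\epsilon'/2$. By (2.10) this means $2\sum_v\mu_v(F_0)<\sum_v\alpha_v$. A maximum of two numbers is at least their mean, so
$$\sum_v\bigl(\deg_vQ+\deg_v(z_vQ-P)\bigr)<0.$$
Let $m,m'$ lie in the supports of $Q,P$ respectively. For $v\nmid S_1$ the summand is at least $\ell_v(m+m')$. Since $\sum_v\ell_v=0$, we obtain
$$\sum_{v\mid S_1}\bigl(\deg_vQ+\deg_v(z_vQ-P)\bigr)<\sum_{v\mid S_1}\ell_v(m+m').\tag{2.12}$$

For $w\in S_1$ and $g\in G$, put $\ell_{w,g}=(n_w/\#G)\,\ell_v$, where $v\mid w$ is the place to which $g$ leads. Then $\ell_{w,g}(m)=\ell_{w,1}(g^{-1}m)$. The forms
$$\ell_i=\sum_{w\in S_1}\ \sum_{g:\,gy_1=y_i}\ell_{w,g}$$
thus have the symmetry required in Lemma 1, and $\sum_i\ell_i=\sum_{v\mid S_1}\ell_v$.

The degree of a polynomial with respect to a sum of forms is at most the sum of its degrees. So the left side of (2.1) is at most
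$$\sum_{w\in S_1}\sum_{g\in G}\bigl(\deg_{w,g}Q+\deg_{w,g}((gy_1)Q-P)\bigr).$$
Since $P/Q$ is fixed by $G$, the number $\deg_{w,g}(gy_1-P/Q)$ does not depend on $g$. Grouping the $g$ according to the place to which they lead, we see that the last sum equals the left side of (2.12). Hence (2.1) holds, and $P/Q$ has one of the three shapes in Lemma 1.

Take a nonzero $a\xi+b\in U$. By assumption, $a(u)\ne0$ at some point of $\Sigma'$. At that point $Q(u)\ne0$ and $x=P(u)/Q(u)$. Since $y_i(u)=\sigma_i(\theta)$, the number $x$ is special for $\theta$. (In the third case we get $x(\theta^j-\theta'^{\,j})=\theta^{j+1}-\theta'^{\,j+1}$, and the two sides cannot vanish because $\theta\ne\theta'$.) This contradiction proves the Claim.

*Step 3: enlarging the lattice.* We use the theorem of Amoroso and Viada [AV, Theorem 6.2]: an equation $a_1X_1+\dots+a_NX_N=1$ with nonzero coefficients has at most $(8N)^{4N^4(N+r+1)}$ solutions without vanishing subsums in a subgroup of $(\overline{\mathbf Q}^\times)^N$ of rank at most $r$.

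At each point of $\Sigma'$, choose a minimal vanishing subsum of $f(u)$ and divide it by one of its terms. There are at most $2^R$ subsums. So there is a nonzero $m\in X$, of length at most $4M+2$, such that $u^m$ is constant on a proportion at least $\exp(-c(r+1)R^6)$ of $\Sigma'$.

Let $\Lambda_1\subset\mathbf Z^n$ be the inverse image of the group generated by the conjugates of $m$. On the subset just found, $\theta^{\tilde m}$ is constant for every $\tilde m\in\Lambda_1$. The lattice $\Lambda_1$ is $G$-stable and has larger rank than $\Lambda$. By Hadamard's inequality, its covolume is at most $(4M+2)^{\operatorname{rank}\Lambda_1}$.

Put $\Lambda'=\mathbf Q\Lambda_1\cap\mathbf Z^n$. Its covolume obeys the same bound and is at least $1$, so $[\Lambda':\Lambda_1]\le(4M+2)^n$. A homomorphism $\Lambda_1\to K^\times$ has at most $[\Lambda':\Lambda_1]$ extensions to $\Lambda'$. After losing this last factor, $\Lambda'$ is admissible. The total loss is at most $\exp(c(r+s)R^6)$, as required. ∎

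*Proof of the Main Theorem.* Set aside the pairs with $3H(x)H(\theta)\in[3,9]$. The others satisfy (2.9) with $\epsilon/2$ in place of $\epsilon$. By Lemma 3, there are at most $e^{c(r+1)}$ possibilities for $L=k(\theta)$.

Fix $L$. If a spread set of solutions had at least $C^{d+1}$ elements, we could apply Lemma 4 successively $n+1$ times, starting with $\Lambda=0$. This would give a sublattice of $\mathbf Z^n$ of rank greater than $n$. So every spread set has fewer than $C^{d+1}$ elements.

Take a maximal spread set. Every solution has its value of $T$ within a factor $2$ of a value on that set. Hence the numbers $e^T$ lie in at most $2C^{d+1}$ intervals $[B,B^2]$. Summing over $L$ gives the stated bound. Finiteness follows from Northcott's theorem. ∎

*Proof of Theorem 1.* The numbers $\theta=\delta u$ lie in a finitely generated group, and so have degree at most some $d$. Take $k=\mathbf Q$, $S=\{\infty\}$ and $x=p/q$. From (1.2),
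$$|1-\theta/x|<|pq|^{-1}(qH(u))^{-\epsilon}\le N_S(x)^{-1}(qH(u))^{-\epsilon}.$$
Since $|p|\le q|\theta|+1\le2qH(\theta)^d$, we have $H(x)H(\theta)\ll(qH(u))^{d+1}$. So, with finitely many exceptions, (1.4) holds with a smaller $\epsilon$.

By the Main Theorem, only finitely many non-special pairs $(\theta,x)$ occur. For each of them $\theta\ne x$, so (1.2) bounds $q$. ∎

*Proof of the Corollary.* We use the following consequence of [CZ, Lemmas 1 and 2]. Let $K/\mathbf Q$ be a finite Galois extension, and let $\beta$ run through distinct elements of a finitely generated subgroup of $K^\times$. Let $\sigma_1,\dots,\sigma_m$ be automorphisms such that each ratio $\sigma_i(\beta)/\sigma_j(\beta)$, $i\ne j$, takes every value finitely often. Then, for fixed $\lambda_i\in K^\times$ and a fixed place $v$,
$$\Bigl|\sum_i\lambda_i\sigma_i(\beta)\Bigr|_v\ge H(\beta)^{-o(1)}\max_i|\sigma_i(\beta)|_v.\tag{2.13}$$

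Suppose that one of the two assertions fails along an infinite sequence. Put $\theta=\delta u$ and $H=H(\theta)$, and let $p$ be an integer nearest to $q\theta$; then $p\ne0$. By Theorem 1, we may assume that (a) holds throughout or that (b) holds throughout, and that $\mathbf Q(\theta)$ is fixed. Each $\theta$ occurs finitely often, so $H\to\infty$.

Put $(\beta,b)=(\theta,p/q)$ in case (a), and $(\beta,b)=(1/\theta,q/p)$ in case (b). Then $b$ is the sum of the conjugates $\beta_1=\beta,\beta_2,\dots,\beta_n$, and $|b-\beta|\ll|\beta|H^{-\epsilon}$.

Pass to a subsequence on which each ratio $\beta_i/\beta_j$ is constant or takes every value finitely often. Group the conjugates with constant ratios into blocks. The Galois group permutes these blocks. The block of $\beta$ has sum $\lambda\beta$, with $\lambda$ constant.

If $\lambda\ne1$, then (2.13), applied to $b-\beta$ grouped by blocks, gives $|b-\beta|\ge|\beta|H^{-o(1)}$. This is false, so the block sum is $\beta$. An automorphism sending $\beta$ to a member of its block fixes that sum, and so fixes $\beta$. Hence all the blocks are singletons. Now (2.13) gives, for each fixed $v$,
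$$\max_{j\ge2}|\beta_j|\le|b-\beta|H^{o(1)},\qquad\max_j|\beta_j|_v\le|b|_vH^{o(1)}.$$

In case (a), the other conjugates of $q\theta$ have modulus at most $\|q\theta\|H^{o(1)}<1$, and its trace is $p$. So $q\theta$ is pseudo-Pisot, which was excluded.

In case (b), we have $|p\beta|_v\le|q|_vH^{o(1)}\le H^{o(1)}$ at each finite place, and $|p\beta|_v\le1$ outside a fixed finite set of places. By the product formula, the norm of $p\beta$ has modulus at least $H^{-o(1)}$. On the other hand $|p\beta|\le2q$, and $|p\beta_j|\le\|q\theta\|\,|\theta|^{-1}H^{o(1)}$ for $j\ge2$. Therefore
$$\|q\theta\|\ge|\theta|\,q^{-1/(n-1)}H^{-o(1)}.$$
This contradicts the assumed inequality, since $|\theta|>1/q$ in the first assertion and $|\theta|\ge1$ in the second. ∎

## §3 Proof of Theorem 2

For bounded $d$, the assertion follows from the Main Theorem in the same way as Theorem 1. So it suffices to show that $d$ is bounded on the solutions of (1.3). In this section, implied constants depend only on $\Gamma$.

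We use Baker's estimate [Ba], in the form given in [Bu, Theorem 1.2]. Fix nonzero algebraic numbers $\eta_0,\dots,\eta_m$. Let $x\in\mathbf Q^\times$, let $b_j$ and $N\ge3$ be integers, and let $B\ge\max\{3,|b_0|,\dots,|b_m|\}$. With principal logarithms, put $\Omega=\sum b_j\log\eta_j-N\log x$. If $\Omega\ne0$, then
$$|\Omega|\ge(\lambda/N)^{C_1\max\{1,h(x)\}}e^{-\lambda B}\qquad\text{for all }0<\lambda<1/2,\tag{3.1}$$
where $C_1$ depends only on the $\eta_j$.

Choose a number field $F$ containing a power of every element of $\Gamma$. The group $\Gamma\cap F^\times$ consists of units outside a finite set of places. So it has a finite set of generators $\eta_1,\dots,\eta_m$. Put $\eta_0=-1$.

Let $(\theta,p,q)$ solve (1.3) with $d$ large, and put $T=\log(2qH(\theta))$. The norm of $\theta$ from $F(\theta)$ to $F$ is $\zeta\theta^{d'}$, where $d'\le d$ and $\zeta\in F(\theta)$ is a root of unity. The order of $\zeta$ is $\ll d^2$. Hence $\theta^N\in F$ for some $N$ with $3\le N\ll d^3$. We can write
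$$\theta^N=\eta_1^{b_1}\cdots\eta_m^{b_m},\qquad|b_j|\ll1+Nh(\theta)\ll NT.$$
Since $\theta^N\in F$, we also have $|\theta|\le H(\theta)^{[F:\mathbf Q]}$. Hence $h(p/q)\ll T$.

Put $z=q\theta/p$. Then $0<|z-1|<e^{-\psi(d)T}<1/2$. So $N\log z$ is a nonzero linear form $\Omega$ as above, with $x=p/q$ and a suitable $b_0\ll NT$. Taking $\lambda=1/N$ in (3.1) gives
$$-\log|N\log z|\le O(T\log N).$$
Since $|\log z|\le2|z-1|$, we obtain $\psi(d)T\ll T\log d$. As $\psi(d)/\log d\to\infty$, the degree $d$ is bounded. ∎

## Appendix

We give examples showing in which respects the statements are sharp.

*The exponent in Theorem 1.* For a fixed real irrational $\delta u$, the convergents satisfy $|\delta qu-p|<1/q$. If the degree is at least $3$, at most two of them are special. So the exponent $1$ cannot be lowered.

*Cases (a) and (b), and the exponent in the Corollary.* Let $L\subset\mathbf R$ have degree $n\ge2$, and let $\Gamma$ be its group of units. By Dirichlet's unit theorem, there are arbitrarily large $\beta\in\Gamma$ whose other conjugates are $\ll\beta^{-1/(n-1)}$. For small $\epsilon$, the choice $\theta=\beta$, $q=1$, $p=\operatorname{Tr}\beta$ gives infinitely many solutions of type (a).

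Now take $\theta=1/\beta$, $p=2$ and $q=2\operatorname{Tr}\beta$. Then
$$0<|q\theta-p|\ll q^{-n/(n-1)},\qquad H(\theta)\le q.$$
These are solutions of type (b). Here $q\theta$ tends to $2$ while its other conjugates tend to infinity, so it is not pseudo-Pisot. Hence $n/(n-1)$ cannot be replaced by a smaller number.

*Case (c).* Let $n=2$ and $U_j=(\beta^j-\beta'^{\,j})/(\beta-\beta')\in\mathbf Z$. For fixed $j\ge1$ and $\beta\to\infty$,
$$|U_j\beta-U_{j+1}|=\beta^{-j},\qquad U_j\sim\beta^{j-1}.$$
So (1.2) holds infinitely often with $\theta=\beta$ and $p/q=U_{j+1}/U_j$, provided $\epsilon<1/j$. Inverting both $\theta$ and $p/q$ gives the index $-j-1$. The remaining indices $0$ and $-1$ do not give a nonzero fraction.

*Intervals in the Main Theorem.* Take $k=\mathbf Q$, $S=\{\infty\}$, $\epsilon=1/3$, and let $\Gamma$ be generated by $2$ and $1+2^{-3N}$, where $N\ge1$. The $N+1$ pairs
$$\theta=2^j(1+2^{-3N}),\qquad x=2^j,\qquad0\le j\le N,$$
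are non-special solutions of (1.4), with $d=s=1$ and $r=2$. So the number of solutions is not bounded in terms of $d,r,s,\epsilon$.

*The function $\psi$ in Theorem 2.* The triples $\theta=2^{1/d}$, $p=q=1$ satisfy (1.3) for all large $d$ if $\psi(d)=\frac12\log d$, and they are not special. So a statement of the shape (1.3) requires at least logarithmic growth of $\psi$.
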